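\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ZZ}{\widehat{\mathbb{Z}}}
\newcommand{\G}{\Gamma}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\kG}{\check{\Gamma}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\kC}{\check{C}}
\newcommand{\hp}{\widehat{\pi}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
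\newcommand{\cD}{\mathcal{D}}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\et}{\mathrm{et}}
\newcommand{\ol}{\overline}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[\'Etale homotopy types of moduli stacks of curves]{Isomorphisms of \'etale homotopy types of moduli stacks of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that moduli stacks of smooth curves of dimension at least $4$, and all their congruence level structures, are determined by their \'etale homotopy types over any finitely generated field of characteristic zero. The result holds in every genus, with no hypothesis on inertia groups and without assuming the congruence subgroup property. The main point is that the Euler characteristics of the finite \'etale coverings define a signed measure on the arithmetic fundamental group, from which the Deligne--Mumford boundary can be recovered.
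\bigskip

\noindent {\bf AMS Math Classification:} 14H10, 14H30, 14F35, 14G32, 20E18, 57K20.
\end{abstract}

\maketitle

\section{Introduction}
Let $S=S_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures, where $2g-2+n>0$. We write $\G(S)$ for its mapping class group and $\cM(S)$ for the Deligne--Mumford (DM) stack over $\Q$ which classifies smooth curves of this topological type. The dimension of $\cM(S)$ is the \emph{modular dimension} $d(S)=3g-3+n$.

Let $k$ be a finitely generated extension of $\Q$, with absolute Galois group $G_k$. The \'etale fundamental group $\hG(S)_k$ of $\cM(S)_k$ is an extension of $G_k$ by the profinite completion $\hG(S)$. The \emph{congruence kernel} $N(S)$ is the kernel of the monodromy representation $\hG(S)\to\Out(\hp_1(S))$. It is trivial for $g\leq 2$ (cf.\ \cite{Asada,hyp}), and its triviality for $g\geq 3$ is the congruence subgroup problem. Dividing by $N(S)$, we obtain the \emph{procongruence} groups $\kG(S)$ and $\kG(S)_k$.

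A \emph{level structure over $k$} is a geometrically connected finite \'etale covering $X\to\cM(S)_k$. Its fundamental group $\Pi_X$ is an open subgroup of $\hG(S)_k$. The image $\check\Pi_X$ of $\Pi_X$ in $\kG(S)_k$ is the \emph{procongruence fundamental group} of $X$. We call $X$ a \emph{congruence} level structure if $\Pi_X$ contains $N(S)$. The stacks $\cM_g$ and $\cM_{g,n}$ themselves, and their abelian level structures, are examples.

In his letter to Faltings \cite{G}, Grothendieck predicted that hyperbolic curves, successive fibrations in such curves, and moduli stacks of curves are \emph{anabelian}, that is, determined by their arithmetic fundamental groups. The case of curves was settled by Nakamura, Tamagawa and Mochizuki (cf.\ \cite{N,T,Mo}). Successive fibrations, which include the moduli spaces of genus $0$, are treated in \cite{IN,Hoshi,SS,Carlson}. These results do not reach $\cM_g$ for large $g$.

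For arbitrary genus, Boggi and Funar \cite{BF} obtained an anabelian theorem under two restrictions. The \'etale fundamental group is replaced by its procongruence quotient. Moreover, isomorphisms are \emph{assumed} to preserve the stabilizers of profinite simple closed curves (the $\ast$-condition), so that the DM boundary is part of the data. A similar condition appears in Boggi's computation of the automorphisms of procongruence mapping class groups \cite{Aut}, where its removal in positive genus is singled out as a major open problem.

The stack $\cM(S)$ is not known to be an \'etale $K(\pi,1)$ for $g\geq 3$. For such spaces, Schmidt and Stix \cite{SS} proposed to formulate anabelian geometry in terms of the \'etale homotopy type $X_\et$. They proved that a smooth variety is determined by $X_\et$ if it embeds in a product of hyperbolic curves. This does not apply to $\cM_g$, which has no nonconstant map to a hyperbolic curve.

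In this paper, we prove that moduli stacks of curves are anabelian in the sense of Schmidt and Stix. We denote by $\Isom_k(X,Y)$ the set of $k$-isomorphisms up to $2$-isomorphism, and by $\Isom_{k_\et}(X_\et,Y_\et)$ the set of isomorphisms over $k_\et$ in the homotopy category of pro-spaces.

\begin{customtheorem}{A}
Let $X$ and $Y$ be congruence level structures over $\cM(S)_k$ and $\cM(S')_k$, respectively, where $d(S)\geq 4$. Then the natural map
\[\Isom_k(X,Y)\to\Isom_{k_\et}(X_\et,Y_\et)\]
is injective and has a retraction $r$, compatible with composition. Every $f\in\Isom_{k_\et}(X_\et,Y_\et)$ induces an outer isomorphism $\check\Pi_X\to\check\Pi_Y$, and $r(f)$ is the unique $k$-isomorphism which induces the same one. In particular, $X$ and $Y$ are isomorphic if and only if their \'etale homotopy types are equivalent over $k_\et$.
\end{customtheorem}

The condition $d(S)\geq 4$ excludes finitely many surfaces, all of genus at most $2$.

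Only a small part of the homotopy type enters the proof. Fix a prime $\ell$. For an open subgroup $W$ of $\hG(S)_k$, let $X_W$ be the associated covering and $k_W$ its field of constants. We consider the Euler characteristic
\[E(W):=\sum_i(-1)^i\,[H^i(X_W\otimes_{k_W}\ol k,\Q_\ell)]\]
in the Grothendieck group of $\ell$-adic representations of $G_{k_W}$. We say that an isomorphism $\alpha\co\Pi_X\to\Pi_Y$ over $G_k$ is \emph{cohomological} if $E(W)=E(\alpha(W))$ for all open subgroups $W$ contained in some fixed one. Over a number field, this holds as soon as corresponding coverings have the same zeta functions at almost all primes, by the trace formula, Chebotarev's theorem and Poincar\'e duality. Our main result is:

\begin{customtheorem}{B}
Let $X$ and $Y$ be arbitrary level structures over $\cM(S)_k$ and $\cM(S')_k$, where $d(S)\geq 4$, and let $\alpha\co\Pi_X\to\Pi_Y$ be a cohomological isomorphism. Then $S'$ is homeomorphic to $S$, and $\alpha$ maps $\Pi_X\cap N(S)$ onto $\Pi_Y\cap N(S')$. After identifying $S'$ with $S$, the induced isomorphism $\check\Pi_X\to\check\Pi_Y$ is conjugation by an element of $\kG(S)$.
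\end{customtheorem}

Thus both the preservation of the congruence kernel and the $\ast$-condition are conclusions. There is also an absolute version, in which no base field is given.

\begin{customtheorem}{C}
Let $X$ and $Y$ be congruence level structures over $\cM(S)$ and $\cM(S')$, defined over possibly different number fields, where $d(S)\geq 4$. If $X_\et$ and $Y_\et$ are homotopy equivalent, then $X$ and $Y$ are isomorphic as stacks.
\end{customtheorem}

For fundamental groups alone, Theorem~B reduces the problem to a question with no arithmetic content. A group is \emph{good} if it has the same cohomology with finite coefficients as its profinite completion.

\begin{customtheorem}{D}
In the situation of Theorem~A, assume that $\G(S)$ and $\G(S')$ are good. Then $X$ and $Y$ are isomorphic over $k$ if and only if $\Pi_X$ and $\Pi_Y$ are isomorphic over $G_k$. If, moreover, $N(S)$ is trivial, then $\Isom_k(X,Y)$ maps bijectively onto the set of outer $G_k$-isomorphisms $\Pi_X\to\Pi_Y$.
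\end{customtheorem}

\begin{remark}
Goodness is known for $g\leq 2$ (cf.\ \cite{Oda}) and is open for $g\geq 3$. So we do not prove Grothendieck's conjecture for fundamental groups alone in genus at least $3$. As in \cite{SS}, we do not prove that $r$ is injective, and the use of weights confines us to finitely generated base fields.
\end{remark}

The article is organized as follows. Section~\ref{defs} fixes the notation and recalls what we need on profinite multicurves.

In Section~\ref{homology}, we study the action of the arithmetic mapping class group on the homology of finite coverings of $S$. The main result (Proposition~\ref{generic}) implies that a Haar-random element of the stabilizer of a profinite multicurve fixes no other curve. It rests on a variant of the linearization of the complex of profinite curves due to Boggi and Zalesskii \cite{BZ}.

Section~\ref{measure} contains the key step. It is classical that the top weight cohomology of a variety is computed by its boundary complex (cf.\ \cite{CGP} for $\cM_g$). As the covering varies, the Euler characteristics of these complexes determine the alternating sum of the Haar measures of all decomposition groups of the boundary. By Section~\ref{homology}, the terms of different codimension are mutually singular, so each of them can be recovered from the sum (Theorem~\ref{boundary}). This replaces Nakamura's weight characterization of the inertia groups of a curve \cite{N}. Counting points on coverings has been used in anabelian geometry since Tamagawa \cite{T}; see also \cite{SS,Cornelissen}.

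In Section~\ref{map}, we attach to $\alpha$ a map of profinite curve complexes, and in Section~\ref{rigidity} we show that it comes from a homeomorphism. The idea of applying Mochizuki's theorems to boundary strata of small dimension and propagating along pants decompositions is taken from \cite{BF}. We use strata of dimension $2$, because an isomorphism of modular curves, such as an Atkin--Lehner involution, need not respect the Farey triangulations. The anabelian theorems of \cite{BF} are not used. Theorems~A, C and D are deduced in Section~\ref{anabelian}.

\section{Definitions}\label{defs}

\subsection{}
We fix an embedding $\ol k\subset\C$ and drop $S$ from the notation $\G,\hG,\kG,\hG_k,\kG_k,N,d$. We assume that $d\geq 4$. Objects attached to the second surface $S'$ carry a prime. We let $\pi=\pi_1(S)$, and denote by $p\co\hG_k\to\kG_k$ the projection.

The cyclotomic character $\chi\co G_k\to\ZZ^\ast$ is regarded as a character of every group mapping to $G_k$. Elements of $\ZZ$ act on $\Q_\ell$-vector spaces through their $\ell$-components. The \emph{$\ell$-part} of an element of a profinite group is its component in the Sylow $\ell$-subgroup of the procyclic group which it generates.

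For $W$ open in $\hG_k$, we let $\ol X_W$ be the normalization in $X_W$ of the DM compactification of $\cM(S)_k$.

\subsection{}
Let $C$ be the curve complex of $S$. For $0\leq j\leq d$, let $C_j$ be the set of multicurves with \emph{$j$ components}. Thus $C_0=\{\emptyset\}$, and $C_1$ is the set of vertices. We put
\[\hC_j:=\varprojlim C_j/\G^\lambda\qquad\mbox{and}\qquad\kC_j:=\hC_j/N,\]
where $\G^\lambda$ runs over the finite index subgroups of $\G$. The sets $\kC_j$ form the procongruence curve complex $\kC$. The orbits of $\hG$ in $\hC_j$, of $\kG$ in $\kC_j$ and of $\G$ in $C_j$ correspond bijectively. The stabilizer of $\s\in C_j$ in either completion is the closure of $\G_\s$.

The set $C_j/\G^\lambda$ parameterizes the geometric components of the codimension $j$ stratum of the compactified level structure (cf.\ Section~6.1 in \cite{BF}). Hence $\hG_k$ acts continuously on $\hC_j$, and $\kG_k$ on $\kC_j$, compatibly with taking faces and vertices.

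The map which assigns to a curve $\g$ the Dehn twist $\tau_\g$ extends equivariantly to $\hC_1$ and to $\kC_1$. Since $\tau_\g$ generates the inertia group $\ZZ(1)$ of the corresponding boundary divisor, we have, in both $\hG_k$ and $\kG_k$:
\begin{equation}\label{conj}
b\,\tau_\g\,b^{-1}=\tau_{b\g}^{\chi(b)}.
\end{equation}
For $\s$ in $\hC_j$ or $\kC_j$, we let $I_\s$ be the closed subgroup generated by the twists about the vertices of $\s$. Its elements are called \emph{multitwists}.

\subsection{}
We need the following results of Boggi (cf.\ Proposition~3.3, Theorem~4.2, Lemma~4.3, Theorem~4.5 and Corollary~6.2 in \cite{B}), in the form given in Theorems~4.5, 4.10 and 4.14 of \cite{BF}.

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}
\item The complex $C$ embeds in $\kC$. An element of $\kC_j$ has $j$ distinct vertices and is determined by them. A vertex is determined by the conjugacy class of the procyclic subgroup of $\hp$ which represents it, and this subgroup is malnormal.
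\item Let $\s\in C_j$ and let $S_i$ be the components of $S\ssm\s$. The elements of $\kG$ which fix the punctures and the oriented curves of $\s$ form an open subgroup of the stabilizer of $\s$. It is a central extension of the product of the pure procongruence mapping class groups of the $S_i$ by $I_\s\cong\ZZ^j$.
\item Every open subgroup of $\kG$ has trivial centralizer.
\end{enumerate}
\end{theorem}

\subsection{}\label{strata}
Let $\s\in C_j$ with $j\geq d-2$. The surfaces $S_i$ then have genus at most $1$, so their congruence kernels are trivial \cite{Asada}. By (2) of Theorem~\ref{known}, the stabilizer of $\s$ in $\kG$ is the profinite completion of $\G_\s$. It follows that
\begin{equation}\label{free}
N\mbox{ acts freely on }\hC_j\mbox{ for }j\geq d-2.
\end{equation}
Let $\mathrm P\cM(S_i)$ be the moduli stack of $S_i$ with ordered punctures. The clutching morphism from $\prod_i\mathrm P\cM(S_i)$ to the boundary of $\cM(S)$ is defined over $\Q$. The fundamental group of its punctured normal bundle is an open subgroup $\cD_\s$ of the stabilizer of $\s$ in $\hG_k$. It fits in an exact sequence, compatible with the maps to $G_k$ and with the topological description of $\G_\s$:
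\begin{equation}\label{stratum}
1\to I_\s\to\cD_\s\to\pi_1^\et\Big(\prod_i\mathrm P\cM(S_i)_k\Big)\to 1.
\end{equation}

\subsection{}
We say that an open subgroup $\Pi$ of $\hG_k$ is \emph{small} if:
\begin{itemize}
\item $\ol X_\Pi$ is a scheme;
\item for $\s\in\hC_d$, the stabilizer of $\s$ in $\Pi\cap\hG$ is contained in $I_\s$;
\item no two vertices of a simplex of $\kC$ lie in the same $\Pi$-orbit.
\end{itemize}
Open subgroups of small subgroups are small, and small subgroups exist. Indeed, the first condition holds inside the pure abelian level of order $3$ (cf.\ Section~2 in \cite{B}). The second can be achieved because there are finitely many orbits in $\hC_d$ and $I_\s$ is open in the stabilizer of $\s$ in $\hG$. For the third, pairs of adjacent vertices form a compact subset of $\kC_1\times\kC_1$ which misses the diagonal.

An element of a small subgroup which fixes a multicurve fixes all its faces.

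\section{Profinite multicurves and the homology of coverings}\label{homology}

\subsection{The subspaces attached to a multicurve}
Let $K$ be an open characteristic subgroup of $\hp$. Let $S_K\to S$ be the associated covering, with deck group $Q_K$, and let $\ol S_K$ be the closed surface obtained by filling in the punctures. Put $H_K:=H_1(\ol S_K,\Q_\ell)$. Pulling back $\Aut(\hp)/\Inn(K)\to\Out(\hp)$ to $\kG_k$, we get an extension of $\kG_k$ by $Q_K$ which acts on $H_K$. We write $\tilde b$ for a lift of $b\in\kG_k$ to this extension.

For $a\in\kG_k$ and $M$ sufficiently divisible, define
\[\lambda_K(a):=\tfrac1M\log(\tilde a^M)\in\operatorname{End}(H_K).\]
This does not depend on the choices, because the extension has an open normal subgroup which meets $Q_K$ trivially. The map $\lambda_K$ is additive on commuting elements. It satisfies $\lambda_K(a^t)=t\lambda_K(a)$ for $t\in\ZZ$, and $\lambda_K(bab^{-1})=\tilde b\,\lambda_K(a)\,\tilde b^{-1}$. For $\s\in\kC_j$, we put
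\[V_{K,\s}:=\sum_{\g\in\s}\im\lambda_K(\tau_\g).\]
By \eqref{conj}, we have $\tilde b\,V_{K,\s}=V_{K,b\s}$.

For $\s\in C_j$, the Picard--Lefschetz formula gives, up to a universal sign:
\begin{equation}\label{PL}
\lambda_K\Big(\prod_{\g\in\s}\tau_\g^{a_\g}\Big)(x)=\sum_c\frac{a_{\g(c)}}{m_c}\,\langle x,c\rangle\,c.
\end{equation}
Here $c$ runs over the components of the preimage of $\s$ in $S_K$, and $c$ covers the curve $\g(c)$ with degree $m_c$. If the $a_\g$ are positive integers, the quadratic form $\sum_c(a_{\g(c)}/m_c)\langle x,c\rangle^2$ is a positive combination of squares on rational homology. The image of the operator \eqref{PL} is then the span of the classes $c$, and its kernel is the orthogonal of this span. In particular, $V_{K,\s}$ is this span, and it is isotropic. Since every $\kG$-orbit meets $C$, the same description applies to all $\s\in\kC_j$.

\begin{lemma}\label{special}
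There are an open characteristic subgroup $K_0$ of $\hp$ and a prime $m$ with the following properties, where $s:=|Q_{K_0}|/m$.
\begin{enumerate}
\item Every $\g\in\kC_1$ has order $m$ in $Q_{K_0}$, and $\dim V_{K_0,\g}\leq s$.
\item If $\rho\in\kC_j$, with $j\geq 1$, and all the $a_\g$ have nonzero $\ell$-component, then the rank of $\lambda_{K_0}(\prod_{\g\in\rho}\tau_\g^{a_\g})$ is greater than $(j-1)s$.
\item The lifts of a nonperipheral simple closed curve are nonseparating in $\ol S_{K_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\pi$ is residually torsion-free nilpotent, and a finitely generated torsion-free nilpotent group embeds in a unitriangular group $U_t(\Z)$. So, given finitely many nontrivial elements of $\pi$, there is a $t$ such that, for all large primes $m$, some homomorphism $\pi\to U_t(\F_m)$ kills none of them. The target has exponent $m$ when $m\geq t$.

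Apply this to one curve of each topological type, and to one nontrivial commutator in the fundamental group of a pair of pants of each type. Choose $m>2(2g-2+n)$, and let $K_0$ be the intersection of the kernels of all homomorphisms $\hp\to U_t(\F_m)$. Then every curve has order $m$ in $Q_{K_0}$, and so has $s$ lifts. This proves (1). Moreover, the image of every pants group has order at least $m^2$.

For (2), we may assume that $\rho\in C_j$. Its preimage has $js$ components. Let $P$ be the number of components of the complement of this preimage in $\ol S_{K_0}$. Then $P\leq(2g-2+n)s/m<s/2$. The operator \eqref{PL} is the composition of three maps:
\begin{itemize}
\item the map $H_{K_0}\to\Q_\ell^{js}$ given by the intersection numbers, with image of codimension $P-1$;
\item an invertible diagonal matrix;
\item the map $\Q_\ell^{js}\to H_{K_0}$ given by the classes $c$, with kernel of dimension $P-1$.
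\end{itemize}
Its rank is therefore at least $js-2(P-1)>(j-1)s$.

Taking $j=1$, we see that some lift of each curve is nonzero in homology. The deck group permutes the lifts transitively, which proves (3).
\end{proof}

The subspaces $V_{K,\s}$ determine $\s$ (cf.\ \cite{BZ}). We need the following version of this fact for inclusions. The argument is modelled on Nakamura's characterization of inertia groups.

\begin{proposition}\label{linear}
Let $\g\in\kC_1$ and $\s\in\kC_j$. If $V_{K,\g}\subseteq V_{K,\s}$ for all $K$, then $\g$ is a vertex of $\s$.
\end{proposition}

\begin{proof}
We may assume that $\s\in C_j$. Let $x\in\hp$ represent $\g$, and put $y:=x^m\in K_0$. By (3) of Lemma~\ref{special}, the class of $y$ in $H_1(\ol S_{K_0},\F_\ell)$ is nonzero.

Let $U$ be an open subgroup of $K_0$ containing $y$, and let $\ol S_U$ be the associated closed surface. Choose $K\subseteq U$ and push forward the inclusion $V_{K,\g}\subseteq V_{K,\s}$. We find that the class of $y$ in $H_1(\ol S_U,\Q_\ell)$ is a linear combination of the components of the preimage of $\s$. Disjoint simple closed curves span a direct summand of the integral homology of a closed surface. So the coefficients can be taken in $\Z_\ell$. Pushing forward to $H_1(\ol S_{K_0},\F_\ell)$, we see that one of these components has degree prime to $\ell$ over its image in $S_{K_0}$.

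Let $\Omega\subset K_0$ be the compact set of all $\hp$-conjugates of the elements $\delta^m$, where $\delta$ runs over representatives of the curves of $\s$. We have shown that, for every $U$, some element of $\Omega$ has its $\ell$-part in $U$. By compactness, some $z\in\Omega$ has its $\ell$-part in the intersection of all the $U$, which is the procyclic group generated by $y$.

Thus the procyclic groups generated by $x$ and by a conjugate of some $\delta$ intersect nontrivially. Both are malnormal, so they coincide. By (1) of Theorem~\ref{known}, $\g$ is a vertex of $\s$.
\end{proof}

\begin{corollary}\label{single}
Let $\rho\in\kC_j$, $\g\in\kC_1$ and $a=\prod_{\delta\in\rho}\tau_\delta^{a_\delta}$. If $\im\lambda_K(a)\subseteq V_{K,\g}$ for all $K$, then $a_\delta$ has zero $\ell$-component for every $\delta\neq\g$.
\end{corollary}

\begin{proof}
Removing from $\rho$ the curves whose exponent has zero $\ell$-component does not change $\lambda_K(a)$. By (1) and (2) of Lemma~\ref{special}, at most one curve $\delta$ remains. If there is one, then $\im\lambda_K(a)=V_{K,\delta}$ for all $K$, and $\delta=\g$ by Proposition~\ref{linear}.
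\end{proof}

\subsection{Generic elements of decomposition groups}
\begin{definition}
Let $\s\in\kC_j$. An element $b\in\kG_k$ is \emph{$\s$-generic} if it fixes every vertex of $\s$ and if, for all $K$ and all lifts $\tilde b$, the endomorphism $\tilde b$ of $H_K/V_{K,\s}$ and the endomorphism $\chi(b)\tilde b$ of $H_K$ have no common eigenvalue.
\end{definition}

\begin{lemma}\label{fixed}
Let $b$ be $\s$-generic.
\begin{enumerate}
\item If $a\in\kG$ and $bab^{-1}=a^{\chi(b)}$, then $\im\lambda_K(a)\subseteq V_{K,\s}$ for all $K$.
\item The vertices of $\kC$ fixed by $b$ are exactly those of $\s$. In particular, $b$ determines $\s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $H_K\to H_K/V_{K,\s}$ induced by $\lambda_K(a)$ intertwines $\chi(b)\tilde b$ with $\tilde b$. These have no common eigenvalue, so the map is zero. This proves (1). If $b$ fixes $\g$, then (1) applies to $a=\tau_\g$, by \eqref{conj}. So (2) follows from Proposition~\ref{linear}.
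\end{proof}

\begin{proposition}\label{generic}
Let $\s\in\kC_j$, and let $D$ be an open subgroup of its stabilizer in $\kG_k$ which fixes every vertex of $\s$. Then almost every element of $D$, for the Haar measure, is $\s$-generic.
\end{proposition}

\begin{proof}
There are countably many $K$, so we may fix one. Write $H=H_K$ and $V=V_{K,\s}$. The subspace $V^\perp$ is the common kernel of the $\lambda_K(\tau_\g)$, for $\g\in\s$. Hence the lifts of elements of $D$ preserve the filtration $V\subseteq V^\perp\subseteq H$. Let $P$ be the image of the group of these lifts in
\[\GL(V)\times\GL(V^\perp/V)\times\GL(H/V^\perp)\times\mathbb G_m,\]
where the last coordinate is $\chi$. Let $\mathbf P$ be the Zariski closure of $P$.

We claim that $\mathbf P$ contains the image of the central cocharacter $w(t):=(t^2,t,1,t^2)$. Choose a finite extension $k_1$ of $k$ and a stable curve over $k_1[[u]]$ with smooth generic fiber, whose special fiber has the topological type of $\s$. Let $F=k_1((u))$. After a conjugation, the resulting homomorphism $G_F\to\kG_k$ takes values in the stabilizer of $\s$. It maps a generator of inertia to a multitwist about $\s$ with positive integer exponents.

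After enlarging $F$, we may assume that $G_F$ maps to $D$, and that the covering associated to $K$ is defined over $F$ and has semistable reduction. Then $H$ is the rational Tate module of the Jacobian of this covering, and $V\subseteq V^\perp\subseteq H$ is its monodromy filtration. The graded pieces are representations of $G_{k_1}$. They come from a torus, an abelian variety and a lattice, respectively (cf.\ \cite{SGA7}).

Since $k_1$ is finitely generated, we can choose a Frobenius element of $G_{k_1}$, with residue field of order $q$. Its image $b_0\in P$ has algebraic eigenvalues, of complex absolute values $q$, $q^{1/2}$, $1$ and $q$ in the four factors. Taking absolute values, we see that every multiplicative relation among these eigenvalues is also satisfied by $w(t)$. So $w(\mathbb G_m)$ lies in the Zariski closure of the group generated by the semisimple part of $b_0$. This proves the claim.

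The elements of $\mathbf P$ which violate the eigenvalue condition form a Zariski closed subset $\mathbf B$, the zero set of a resultant. Multiplying an element by $w(t)$ multiplies its eigenvalues on $H/V$ by $1$ or $t$. It multiplies the eigenvalues of $\chi(b)\tilde b$ on $H$ by $t^2$, $t^3$ or $t^4$. Hence $\mathbf B$ meets each coset of $w(\mathbb G_m)$ in a finite set, and so contains no connected component of $\mathbf P$. Such a subset meets the compact $\ell$-adic Lie group $P$ in a set of Haar measure zero (cf.\ Section~5.2 in \cite{Serre}).
\end{proof}

All our profinite spaces are metrizable. The sets of generic elements used below are projections of Borel sets, and are therefore measurable for every finite Borel measure.

\section{The boundary measure}\label{measure}
In this section, $\Pi$ is a small subgroup of $\hG_k$.

\subsection{Euler characteristics of boundary complexes}
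For an open subgroup $W$ of $\Pi$, put
\[e(W):=\sum_{j=0}^d(-1)^j\,|\hC_j/W|.\]

\begin{lemma}\label{weights}
The multiplicity of $\Q_\ell(-d)$ in $E(W)$ is $e(W)$.
\end{lemma}

\begin{proof}
Let $\iota\co X_W\hookrightarrow\ol X_W$ be the inclusion, and let $Z_j$ be the codimension $j$ stratum of $\ol X_W$. By Abhyankar's lemma, $Z_j$ is smooth of dimension $d-j$, and near a point of $Z_j$ the variety $X_W$ is a Kummer covering of the complement of $j$ coordinate hyperplanes. Since $W$ is small, monodromy along $Z_j$ does not permute these $j$ branches. So the restriction of $R^a\iota_\ast\Q_\ell$ to $Z_j$ is a sum of $\binom ja$ copies of $\Q_\ell(-a)$. By the Leray spectral sequence and the additivity of cohomology with compact supports:
\[E(W)=\sum_{j,a,i}(-1)^{a+i}\binom ja\,[H^i_c(Z_j\otimes_{k_W}\ol k,\Q_\ell)(-a)].\]
By \cite{Deligne}, the term indexed by $(j,a,i)$ has weights at most $i+2a$. We have $i\leq 2(d-j)$ and $a\leq j$, so weight $2d$ occurs only for $i=2(d-j)$ and $a=j$. That term is the permutation representation on the geometric components of $Z_j$, twisted by $\Q_\ell(-d)$, and it has sign $(-1)^j$. The number of Galois orbits of these components is $|\hC_j/W|$.
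\end{proof}

\subsection{Haar measures of decomposition groups}
For $\s\in\hC_j$, let $D_\s$ be its stabilizer in $\Pi$. Let $\nu_\s$ be the distribution of $xbx^{-1}$, where $x\in\Pi$ and $b\in D_\s$ are independent and Haar-distributed. This is a probability measure on $\Pi$ which only depends on the orbit of $\s$. On sets invariant under conjugation, it agrees with the Haar measure of $D_\s$.

\begin{definition}
For $0\leq j\leq d$, we put
\[\mu_j:=\sum_{\s\in\hC_j/\Pi}\nu_\s\qquad\mbox{and}\qquad B_j:=\bigcup_{\s\in\hC_j}D_\s.\]
The \emph{boundary measure} of $\Pi$ is the signed measure $\Theta:=\sum_j(-1)^j\mu_j$. We let $B_{d+1}:=\emptyset$.
\end{definition}

The set $B_j$ is compact and is the support of $\mu_j$. The measure $\mu_0$ is the Haar measure of $B_0=\Pi$.

\begin{lemma}\label{singular}
We have $B_{j+1}\subseteq B_j$ and $\mu_j(B_{j+1})=0$.
\end{lemma}

\begin{proof}
The inclusion holds because $\Pi$ is small. For the same reason, the image in $\kG_k$ of an element of $B_{j+1}$ fixes at least $j+1$ vertices of $\kC$. On the other hand, for $\s\in\hC_j$, the group $p(D_\s)$ is open in the stabilizer of the image of $\s$ in $\kC_j$. By Proposition~\ref{generic} and Lemma~\ref{fixed}, almost all its elements fix exactly $j$ vertices.
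\end{proof}

\begin{theorem}\label{boundary}
Let $\Pi\subseteq\hG_k$ and $\Pi'\subseteq\hG'_k$ be small subgroups. Let $\alpha\co\Pi\to\Pi'$ be an isomorphism over $G_k$ such that $E(W)=E(\alpha(W))$ for all open $W\subseteq\Pi$. Then $d=d'$ and, for all $j$:
\[\alpha(B_j)=B'_j\qquad\mbox{and}\qquad\alpha_\ast\mu_j=\mu'_j.\]
\end{theorem}

\begin{proof}
Let $W_0$ be an open normal subgroup of $\Pi$ and $Q=\Pi/W_0$. The $\mu_j$-measure of the coset corresponding to $x\in Q$ is the number of fixed points of $x$ on $\hC_j/W_0$, divided by $|Q|$. So the image of $\Theta$ on $Q$ has for density a virtual permutation character $\theta_Q$. For $W_0\subseteq W\subseteq\Pi$, the scalar product of $\theta_Q$ with the permutation character of $\Pi/W$ is $e(W)$.

A virtual permutation character which is orthogonal to all permutation characters is orthogonal to itself, and so is zero. Hence the numbers $e(W)$ determine $\Theta$. By Lemma~\ref{singular}, $\Theta$ agrees with the Haar measure outside the null set $B_1$. In particular, the numbers $e(W)$ are not all zero.

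The cohomology of a variety of dimension $d'$ has weights at most $2d'$. So Lemma~\ref{weights} shows that $d\leq d'$ and then, by symmetry, that $d=d'$. The same lemma now gives $e(W)=e(\alpha(W))$ for all $W$. Therefore $\alpha_\ast\Theta=\Theta'$.

It remains to recover $B_j$ and $\mu_j$ from $\Theta$. By Lemma~\ref{singular}, the measure $\mu_i$ is concentrated on $B_i\ssm B_{i+1}$. So the restriction of $\Theta$ to $B_j$ is $\sum_{i\geq j}(-1)^i\mu_i$, a sum of mutually singular terms. In its Jordan decomposition, the part of sign $(-1)^{j+1}$ is $\mu_{j+1}+\mu_{j+3}+\cdots$, whose support is $B_{j+1}$. Starting from $B_0=\Pi$, this determines all the $B_j$. Finally, $\mu_j$ is the restriction of $(-1)^j\Theta$ to $B_j\ssm B_{j+1}$.
\end{proof}

\section{From fundamental groups to curve complexes}\label{map}
From now on, $\alpha\co\Pi_X\to\Pi_Y$ is as in Theorem~B. We choose an open subgroup $\Pi$ of $\Pi_X$ such that $\Pi$ and $\Pi':=\alpha(\Pi)$ satisfy the hypotheses of Theorem~\ref{boundary}. We put
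\[\beta:=p'\circ\alpha\co\Pi_X\to\kG'_k.\]
We do not know yet that $\beta$ is trivial on $\Pi_X\cap N$. However, Theorem~\ref{boundary} has the following consequences.

\begin{lemma}\label{two}
Let $\s\in\hC_j$.
\begin{enumerate}
\item If $j\geq d-2$, then $\beta$ is injective on $D_\s$.
\item For almost all $b\in D_\s$, the element $\beta(b)$ is $\s'$-generic for some $\s'\in\kC'_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): We have $\alpha(D_\s)\subseteq B'_j$, and $B'_j\cap N'=\{1\}$ by \eqref{free}.

(2): Consider the elements of $\Pi'$ whose image is generic for some element of $\kC'_j$. They form a set which is invariant under conjugation and, by Proposition~\ref{generic}, of full $\mu_j'$-measure. Its preimage under $\alpha$ has full $\mu_j$-measure, and hence full $\nu_\s$-measure.
\end{proof}

\subsection{The map on curves}
\begin{proposition}\label{Phi}
There is a unique map $\Phi\co\hC_1\to\kC'_1$ such that, whenever $t>0$ is an integer with $\tau_\g^t\in\Pi$, the $\ell$-part of $\beta(\tau_\g^t)$ is a nontrivial element of $I_{\Phi(\g)}$. Moreover:
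\begin{enumerate}
\item $\Phi$ is continuous, and $\Phi(x\g)=\beta(x)\Phi(\g)$ for all $x\in\Pi_X$;
\item $\Phi$ maps the vertices of each $\s\in\hC_j$ bijectively onto those of an element $\Phi(\s)\in\kC'_j$;
\item for almost all $b\in D_\s$, the element $\beta(b)$ is $\Phi(\s)$-generic.
\end{enumerate}
\end{proposition}

\begin{proof}
The twist $\tau_\g^t$ fixes every element of $\hC_d$ which has $\g$ as a vertex. So $\alpha(\tau_\g^t)$ lies in $B'_d\cap\hG'$. Since $\Pi'$ is small, $a:=\beta(\tau_\g^t)$ is a multitwist. By (1) of Lemma~\ref{two}, its $\ell$-part is nontrivial.

By (2) of the same lemma, there are $b\in D_\g$ and $\g'\in\kC'_1$ such that $\beta(b)$ is $\g'$-generic. By \eqref{conj}, we have $\beta(b)a\beta(b)^{-1}=a^{\chi(b)}$, and $\chi(b)=\chi(\beta(b))$. So Lemma~\ref{fixed} gives $\im\lambda_K(a)\subseteq V_{K,\g'}$ for all open characteristic subgroups $K$ of $\hp'$. By Corollary~\ref{single}, the $\ell$-part of $a$ lies in $I_{\g'}$. We put $\Phi(\g):=\g'$. Then
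\begin{equation}\label{image}
\im\lambda_K(\beta(\tau_\g^t))=V_{K,\Phi(\g)}\qquad\mbox{for all }K.
\end{equation}
The left hand side does not depend on $t$. By Proposition~\ref{linear}, this identity determines $\Phi(\g)$, which proves uniqueness. Equivariance follows from \eqref{image} and \eqref{conj}. It implies continuity, since $\Pi_X$ has finitely many orbits in $\hC_1$.

Let now $\s\in\hC_j$. The vertices $\Phi(\g)$, for $\g\in\s$, are distinct. Otherwise $\beta$ would map a subgroup $\Z_\ell^2$ of $I_\s\cap\Pi$ into a procyclic group, contradicting (1) of Lemma~\ref{two} for a maximal multicurve containing $\s$.

For almost all $b\in D_\s$, the element $\beta(b)$ is $\s'$-generic for some $\s'\in\kC'_j$. It fixes the $j$ vertices $\Phi(\g)$. By (2) of Lemma~\ref{fixed}, these are exactly the vertices of $\s'$. This proves (2) and (3).
\end{proof}

\begin{proposition}\label{open}
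For every $\s\in\hC_j$, the group $\beta(D_\s)$ is open in the stabilizer of $\Phi(\s)$ in $\kG'_k$.
\end{proposition}

\begin{proof}
Let $\check D$ be the stabilizer of $\Phi(\s)$ in the open subgroup $p'(\Pi')$, and put $\Delta:=\beta(D_\s)\subseteq\check D$. Let $W$ be an open normal subgroup of $p'(\Pi')$. Let $A_W$ be the set of elements of $\Pi'$ whose image lies in $W$ and is generic for some multicurve in the $\Pi'$-orbit of $\Phi(\s)$. This set is invariant under conjugation. By Theorem~\ref{boundary} and (3) of Proposition~\ref{Phi}:
\[\mu'_j(A_W)=\mu_j(\alpha^{-1}(A_W))\geq\nu_\s(\alpha^{-1}(A_W))=\frac1{[\Delta:\Delta\cap W]}.\]

We now bound $\mu'_j(A_W)=\sum_\rho\nu'_\rho(A_W)$ from above. A generic element determines its multicurve. So only those orbits $\rho\in\hC'_j/\Pi'$ contribute which lie over the orbit of $\Phi(\s)$. For such an orbit, choose a representative $\rho$ over $\Phi(\s)$. Then $\Delta_\rho:=p'(D'_\rho)$ is open in $\check D$, and
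\[\nu'_\rho(A_W)=\frac1{[\Delta_\rho:\Delta_\rho\cap W]}\leq\frac{[\check D:\Delta_\rho]}{[\check D:\check D\cap W]}.\]
It follows that $[\check D:\check D\cap W]\leq c\,[\Delta:\Delta\cap W]$, where $c:=\sum_\rho[\check D:\Delta_\rho]$ does not depend on $W$. Hence $[\check D:\Delta]\leq c$.
\end{proof}

\subsection{Strata of dimension two}
A \emph{hyperbolic polycurve of dimension $2$} is a family of hyperbolic curves over a hyperbolic curve. A connected finite \'etale covering of such a surface is again one, over its field of constants, and its geometric fundamental group is center-free (cf.\ Section~2 in \cite{Hoshi}). We use the following theorem of Mochizuki (cf.\ Theorem~D in \cite{Mo}, and also \cite{Hoshi}).

\begin{theorem}\label{Mochizuki}
Let $Z$ and $Z'$ be hyperbolic polycurves of dimension $2$ over a finitely generated extension $k_1$ of $\Q$. Every isomorphism $\pi_1^\et(Z)\to\pi_1^\et(Z')$ over $G_{k_1}$ is induced by a $k_1$-isomorphism $Z\to Z'$, up to conjugation by an element of the geometric fundamental group of $Z'$.
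\end{theorem}

We also use Royden's theorem, in the form given by Earle and Kra \cite{EK}. For $S=S_{0,5}$ or $d(S)\geq 4$, every biholomorphic automorphism of the Teichm\"uller space $\cT(S)$ is induced by an element of $\G(S)$. Recall that the hyperelliptic involution identifies $\cT(S_{1,2})$ with $\cT(S_{0,5})$. It also identifies the two curve complexes, and corresponding Dehn twists up to positive powers (cf.\ \cite{Luo}).

We say that $\kappa\in C_{d-2}$ has \emph{connected type} if $S\ssm\kappa$ has a component of modular dimension $2$. Otherwise, $S\ssm\kappa$ has two components of modular dimension $1$.

\begin{proposition}\label{dimtwo}
Let $\kappa\in C_{d-2}$ have connected type. There are $v\in\kG'$, $\kappa_0\in C'_{d-2}$ and a simplicial isomorphism $\theta\co\Link_C(\kappa)\to\Link_{C'}(\kappa_0)$ such that $\Phi(\kappa)=v\kappa_0$ and $\Phi(\g)=v\,\theta(\g)$ for all vertices $\g$ of $\Link_C(\kappa)$.

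Moreover, for such a $\g$ and $t>0$ sufficiently divisible, $\beta(\tau_\g^t)$ has the same $\ell$-part as $\tau_{\Phi(\g)}^{t'}$, for some integer $t'>0$.
\end{proposition}

\begin{proof}
We are free to compose $\beta$ with conjugation by an element of $\kG'$, and to translate $\Phi$ accordingly. So we may assume that $\Phi(\kappa)=\kappa_0\in C'_{d-2}$. By \eqref{free}, we can identify $\cD'_{\kappa_0}$ with its image in $\kG'_k$.

By Lemma~\ref{two} and Proposition~\ref{open}, $\beta$ maps an open subgroup $D$ of $\cD_\kappa$ isomorphically onto an open subgroup $D'$ of $\cD'_{\kappa_0}$. For each of $\kappa$ and $\kappa_0$, the stack in the sequence \eqref{stratum} is $\cM_{0,5}$, $\cM_{1,2}$ or a product of two moduli stacks of dimension $1$. Each of these has a finite \'etale covering which is a hyperbolic polycurve. After shrinking $D$, the groups $D/(D\cap I_\kappa)$ and $D'/(D'\cap I_{\kappa_0})$ are therefore the fundamental groups of hyperbolic polycurves $Z$ and $Z'$, over the same finite extension $k_1$ of $k$.

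The group $D\cap I_\kappa$ is central in $D\cap\hG$, with center-free quotient. So it is the center of $D\cap\hG$, and similarly for $D'$. Hence $\beta$ descends to an isomorphism $\pi_1^\et(Z)\to\pi_1^\et(Z')$ over $G_{k_1}$. By Theorem~\ref{Mochizuki}, after conjugating $\beta$ by an element of $D'\cap\kG'$, this isomorphism is induced by an isomorphism $Z\to Z'$. Its geometric part is then the completion of an isomorphism of topological fundamental groups, induced by a biholomorphism of the universal covers of $Z(\C)$ and $Z'(\C)$.

The first universal cover is $\cT(S_{0,5})$, whose automorphism group is discrete. So the second is not a product of two discs, and $\kappa_0$ has connected type. By Royden's theorem, the biholomorphism comes from an element of $\G(S_{0,5})$. It thus induces a simplicial isomorphism $\theta$ of the links such that, for $t>0$ sufficiently divisible:
\[\beta(\tau_\g^t)=\tau_{\theta(\g)}^{t'}\,c,\qquad\mbox{with }t'>0\mbox{ and }c\in I_{\kappa_0}.\]
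This is a multitwist about $\kappa_0\cup\{\theta(\g)\}$. By \eqref{image} and Corollary~\ref{single}, we have $\theta(\g)=\Phi(\g)$, and the $\ell$-part of $c$ is trivial.
\end{proof}

\section{Rigidity of the map of curve complexes}\label{rigidity}

\subsection{Leaves}
A \emph{leaf} of $\kC'$ is a subcomplex of the form $vC'$, with $v\in\kG'$. Vertices of a leaf which span a simplex of $\kC'$ span a simplex of the leaf, because Dehn twists commute only if their curves are disjoint.

\begin{lemma}\label{leaves}
Let $\cL$ be a leaf containing $\s'\in\kC'_d$.
\begin{enumerate}
\item The leaves containing $\s'$ are the $a\cL$, for $a=\prod_{\delta\in\s'}\tau_\delta^{a_\delta}\in I_{\s'}$.
\item For $\delta\in\s'$, the link of $\s'\ssm\{\delta\}$ in $a\cL$ only depends on $a_\delta$. If it equals the link of $\s'\ssm\{\delta\}$ in $\cL$, then $a_\delta\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
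We may assume that $\cL=C'$.

(1): If $\s'\in vC'$, then $v^{-1}\s'$ and $\s'$ are simplices of $C'$ in the same $\kG'$-orbit, and hence in the same $\G'$-orbit. Multiplying $v$ on the right by an element of $\G'$, we may assume that $v$ fixes $\s'$. The stabilizer of $\s'$ is the closure of $\G'_{\s'}$. This closure is $I_{\s'}\cdot\G'_{\s'}$, since multitwists have finite index in $\G'_{\s'}$.

(2): Put $\rho=\s'\ssm\{\delta\}$. The twists about the curves of $\rho$ fix its link pointwise, which gives the first assertion. The component of $S'\ssm\rho$ containing $\delta$ is of type $(1,1)$ or $(0,4)$. Put $r=1$ in the first case and $r=2$ in the second. For a suitable curve $\epsilon$ in this component, its pure mapping class group has a representation in $\SL_2(\Z)$ with
\[\tau_\delta\mapsto\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad\tau_\epsilon\mapsto\begin{pmatrix}1&0\\-r&1\end{pmatrix}.\]
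By Section~\ref{strata}, this induces a continuous representation in $\SL_2(\ZZ)$ of the open subgroup of the stabilizer of $\rho$ described in (2) of Theorem~\ref{known}.

If the two links agree, then $\tau_\delta^{a_\delta}\tau_\epsilon\tau_\delta^{-a_\delta}$ is the twist about a curve of $C'$ in this component. So its matrix is integral. The upper left entry is $1-r^2a_\delta$. Since $\ZZ/\Z$ is torsion-free, we get $a_\delta\in\Z$.
\end{proof}

\begin{definition}
A leaf $\cL$ \emph{carries} a multicurve $\kappa$ of $C$ if it contains $\Phi(\kappa)$ and $\Phi$ restricts to a simplicial isomorphism $\Link_C(\kappa)\to\Link_{\cL}(\Phi(\kappa))$.
\end{definition}

A leaf which carries $\kappa$ carries all multicurves containing $\kappa$. By Proposition~\ref{dimtwo}, each $\kappa\in C_{d-2}$ of connected type is carried by some leaf.

\begin{proposition}\label{oneleaf}
There is a leaf which carries every element of $C_{d-2}$.
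\end{proposition}

\begin{proof}
Let us say that a leaf is \emph{adapted} to $\s\in C_d$ if it carries the $d$ faces $\s\ssm\{\g\}$.

We first find a leaf adapted to a given $\s$. Each face $\s\ssm\{\g\}$ contains an element of $C_{d-2}$ of connected type: it suffices to remove a curve which bounds the component of modular dimension $1$. So this face is carried by a leaf $\cL_\g$, which contains $\Phi(\s)$. Fix a leaf $\cL_0$ containing $\Phi(\s)$. By Lemma~\ref{leaves}, we can write $\cL_\g=a^{(\g)}\cL_0$, with $a^{(\g)}\in I_{\Phi(\s)}$. Let $a\in I_{\Phi(\s)}$ be the multitwist whose exponent at each $\Phi(\g)$ is that of $a^{(\g)}$. By (2) of the lemma, $a\cL_0$ is adapted to $\s$.

Next, let $\cL$ be adapted to $\s$. We claim that $\cL$ carries every $\kappa=\s\ssm\{\g_1,\g_2\}$.

Suppose that $\kappa$ has connected type. Then it is carried by a leaf $a\cL$, with $a\in I_{\Phi(\s)}$. Both $\cL$ and $a\cL$ carry $\s\ssm\{\g_1\}$ and $\s\ssm\{\g_2\}$. By (2) of Lemma~\ref{leaves}, the exponents of $a$ at $\Phi(\g_1)$ and $\Phi(\g_2)$ are integers. Hence $a\cL=a'\cL$ for some $a'\in I_{\Phi(\kappa)}$. Since $a'$ fixes $\Link_\cL(\Phi(\kappa))$ pointwise, $\cL$ carries $\kappa$.

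Suppose that $\kappa$ does not have connected type. Then its link is the join of the sets $F_i:=\Link_C(\s\ssm\{\g_i\})$, for $i=1,2$. The map $\Phi$ sends $F_i$ bijectively onto the corresponding link $F'_i$ in $\cL$. Every curve of $F'_1$ is adjacent to every curve of $F_2'$, because $\Phi$ is simplicial. This is impossible inside a connected surface of modular dimension $2$. So $\Link_\cL(\Phi(\kappa))$ is the join of $F'_1$ and $F'_2$, and again $\cL$ carries $\kappa$. This proves the claim.

Let now $\s_1\in C_d$ share $d-1$ curves with $\s$. Each face of $\s_1$ with $d-1$ curves contains a face of $\s$ with $d-2$ curves. By the claim, $\cL$ is adapted to $\s_1$. Any two pants decompositions are connected by a sequence of such moves \cite{HT}. So $\cL$ is adapted to all of them, and the claim gives the proposition.
\end{proof}

\begin{theorem}\label{homeo}
There are $v\in\kG'$ and a homeomorphism $h\co S\to S'$ such that $\Phi(\g)=v\,h(\g)$ for all $\g\in C_1$.
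\end{theorem}

\begin{proof}
Let $\cL=vC'$ be the leaf given by Proposition~\ref{oneleaf}. Then $\Phi$ restricts to a simplicial map $C\to\cL$. We show, by descending induction on $j\leq d-2$, that $\cL$ carries every $\kappa\in C_j$.

Let $j\leq d-3$. By the induction hypothesis, the map $\Link_C(\kappa)\to\Link_\cL(\Phi(\kappa))$ is an isomorphism on the link of each vertex. So it is a covering map. Its source and its target are joins of curve complexes of surfaces whose modular dimensions add up to at least $3$.

By Harer's theorem \cite{Harer}, a curve complex is connected in modular dimension at least $2$, and simply connected in modular dimension at least $3$. A join of three nonempty complexes, or of a nonempty complex and a connected one, is simply connected. So the source and the target are simply connected, and the covering is an isomorphism.

For $j=0$, we find that $v^{-1}\Phi\co C\to C'$ is an isomorphism. By the theorem of Ivanov, Korkmaz and Luo \cite{Ivanov,Korkmaz,Luo}, an isomorphism between curve complexes of surfaces of modular dimension at least $4$ is induced by a homeomorphism.
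\end{proof}

\subsection{Proof of Theorem~B}
An element of $\kG'$ which fixes all vertices of $\kC'$ commutes with all Dehn twists. These generate an open subgroup, so the element is trivial, by (3) of Theorem~\ref{known}.

Let $v$ and $h$ be as in Theorem~\ref{homeo}, and let $x\in\G\cap\Pi_X$. Since $\Phi$ is equivariant, the elements $\beta(x)$ and $v(hxh^{-1})v^{-1}$ act in the same way on the dense subset $vC'_1$ of $\kC'_1$. So they are equal. In particular, for $\g\in C_1$ and $t>0$ sufficiently divisible, $\beta(\tau_\g^t)=\tau_{\Phi(\g)}^{\pm t}$, with the minus sign exactly when $h$ reverses the orientation. The last assertion of Proposition~\ref{dimtwo} excludes the minus sign.

We now use $h$ to identify $S'$ with $S$. By continuity, $\Phi$ is the projection $\hC_1\to\kC_1$ followed by $v$. For any $x\in\Pi_X$, the elements $\beta(x)$ and $v\,p(x)\,v^{-1}$ then act in the same way on $\kC_1$, and they have the same image in $G_k$. Their quotient lies in $\kG$ and fixes all vertices. Therefore
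\[p(\alpha(x))=v\,p(x)\,v^{-1}\qquad\mbox{for all }x\in\Pi_X.\]
This identity contains all the assertions of the theorem.\qed

\section{Anabelian properties of moduli stacks of curves}\label{anabelian}

\subsection{Cohomological isomorphisms}
\begin{corollary}\label{unique}
Let $X$ and $Y$ be congruence level structures as in Theorem~A, and let $\alpha\co\Pi_X\to\Pi_Y$ be a cohomological isomorphism. There is a unique element of $\Isom_k(X,Y)$ which induces the same isomorphism $\check\Pi_X\to\check\Pi_Y$ as $\alpha$, up to conjugation by $\check\Pi_Y\cap\kG'$.
\end{corollary}

\begin{proof}
By Theorem~B, we may assume that $S'=S$ and that $\alpha$ induces conjugation by some $v\in\kG$. Lift $v$ to $\hat v\in\hG$. Since $\Pi_X$ and $\Pi_Y$ contain $N$, we have $\Pi_Y=\hat v\,\Pi_X\hat v^{-1}$. So $\hat v$ defines an isomorphism $X\to Y$ of coverings of $\cM(S)_k$, which has the required property.

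For uniqueness, let $\phi_1$ and $\phi_2$ be two such isomorphisms. By Royden's theorem, over $\C$, each $\phi_i$ lifts to the automorphism of $\cT(S)$ given by some $v_i\in\G$. It then induces conjugation by $v_i$ on geometric fundamental groups. By (3) of Theorem~\ref{known}, we have $v_2v_1^{-1}\in\G\cap\check\Pi_Y$. This group is the topological fundamental group of $Y_\C$, because $Y$ is a congruence level structure. So $\phi_1$ and $\phi_2$ are $2$-isomorphic over $\C$. The stack $Y$ has no generic automorphisms, so the $2$-isomorphism is unique and descends to $k$.
\end{proof}

\begin{lemma}\label{criterion}
Let $\alpha\co\Pi_X\to\Pi_Y$ be an isomorphism over $G_k$. Suppose that there are isomorphisms of \'etale cohomology groups $H^i(Y,M)\cong H^i(X,\alpha^\ast M)$, for all $i$, which are natural in the finite $\Pi_Y$-module $M$. Then $\alpha$ is cohomological.
\end{lemma}

\begin{proof}
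Let $W$ be open in $\Pi_X$. Let $W_1$ run over the open normal subgroups of $W$ which contain $W\cap\hG$. Take for $M$ the module of functions $\Pi_Y/\alpha(W_1)\to\Z/\ell^t$, on which $W/W_1$ acts by right translations. By naturality, we get $W/W_1$-equivariant isomorphisms
\[H^i(Y_{\alpha(W_1)},\Z/\ell^t)\cong H^i(X_{W_1},\Z/\ell^t),\]
compatible with changes of $W_1$ and $t$. Take the direct limit over $W_1$, and then the inverse limit over $t$. We obtain $G_{k_W}$-equivariant isomorphisms between the geometric $\ell$-adic cohomology groups of $Y_{\alpha(W)}$ and $X_W$.
\end{proof}

\subsection{Proof of Theorem~A}
An element $f\in\Isom_{k_\et}(X_\et,Y_\et)$ induces an isomorphism $\alpha\co\Pi_X\to\Pi_Y$ over $G_k$. Since $G_k$ is center-free, $\alpha$ is well defined up to conjugation by the geometric fundamental group of $Y$ (cf.\ Section~2.2 in \cite{SS}). \'Etale cohomology with finite local coefficients is the cohomology of the \'etale homotopy type. So $\alpha$ satisfies the hypothesis of Lemma~\ref{criterion}.

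Let $r(f)$ be the $k$-isomorphism given by Corollary~\ref{unique}. By uniqueness, $r$ is compatible with composition, and $r(\phi_\et)=\phi$ for all $\phi\in\Isom_k(X,Y)$.\qed

\subsection{Proof of Theorem~C}
Let $k$ and $k'$ be the fields of definition of $X$ and $Y$, and let $\alpha\co\Pi_X\to\Pi_Y$ be induced by a homotopy equivalence. The absolute Galois group of a number field has no nontrivial topologically finitely generated closed normal subgroup (cf.\ Proposition~16.11.6 in \cite{FJ}). So $\alpha$ preserves the geometric fundamental groups and induces an isomorphism $G_k\to G_{k'}$. By the Neukirch--Uchida theorem (cf.\ Theorem~12.2.1 in \cite{NSW}), the latter is conjugation by an element of $G_\Q$.

Lift this element to $y\in\hG'_\Q$. The subgroup $y^{-1}\Pi_Yy$ defines a congruence level structure $Y_1$ over $k$, which is isomorphic to $Y$ as a stack. The resulting isomorphism $\Pi_X\to\Pi_{Y_1}$ lies over $G_k$ and is still induced by a homotopy equivalence. By Lemma~\ref{criterion} and Corollary~\ref{unique}, $X$ is isomorphic to $Y_1$.\qed

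\subsection{Proof of Theorem~D}
If $\G$ is good, so are its finite index subgroups. Since Teichm\"uller space is contractible, the comparison theorem and the Hochschild--Serre spectral sequence then give natural isomorphisms $H^i(\Pi_X,M)\cong H^i(X,M)$ for all finite $\Pi_X$-modules $M$. The same holds for $Y$. By Lemma~\ref{criterion}, every isomorphism $\Pi_X\to\Pi_Y$ over $G_k$ is cohomological. Both assertions now follow from Corollary~\ref{unique}.\qed

\end{document}
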